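\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\As}{\mathfrak A}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Excision in relative K-homology]{Excision in relative K-homology and amalgamated free products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction.}

The extension theory of Brown, Douglas and Fillmore, \cite{BDF}, was made relative by Manuilov and Thomsen in \cite{MT1}. To an inclusion $i:J\to A$ of separable $C^*$-algebras and a stable $C^*$-algebra $B$ they attach a group $\Ext^{-1}_J(A,B)$, built from extensions of $A$ by $B$ with a prescribed splitting over $J$. They identify it with $KK(C_i,B)$, where $C_i$ is the mapping cone of $i$, provided that some absorbing representation of $A$ stays absorbing on $J$. This hypothesis comes from Thomsen's work on amalgamated free products, \cite{Th}.

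The link between the two subjects is excision. Suppose that $J$ is contained in both $A_1$ and $A_2$, and let $X=A_1*_JA_2$ be the full amalgamated free product. Excision asks that the pair $A_2\subseteq X$ have the same relative groups as the pair $J\subseteq A_1$. In Mayer--Vietoris form it asks that the sequences
\begin{gather}
F(X,B)\xrightarrow{(j_1^*,\,j_2^*)}F(A_1,B)\oplus F(A_2,B)\xrightarrow{i_1^*-i_2^*}F(J,B),\label{contra}\\
F(B,J)\xrightarrow{(i_{1*},\,i_{2*})}F(B,A_1)\oplus F(B,A_2)\xrightarrow{j_{1*}-j_{2*}}F(B,X)\label{co}
\end{gather}
be parts of six-term exact sequences for every separable $B$. Here $i_k:J\to A_k$ and $j_k:A_k\to X$ are the canonical maps, and $F$ is $KK$-theory or $E$-theory.

Cuntz, \cite{C}, obtained such a sequence in K-theory when both $A_k$ retract onto $J$, and conjectured that it exists in general. The bivariant conjecture is due to Cuntz and Germain, cf. \cite{C}, \cite{G} and the introduction of \cite{Th}. In its precise form it says that a certain $*$-homomorphism $G$, recalled in Section \ref{amalgams}, is invertible. It is known in $KK$-theory when there are conditional expectations $A_k\to J$, \cite{Th}, \cite{FG}, and when all three algebras are nuclear, \cite{Th}. In $E$-theory Thomsen proved it when there are completely positive contractions $A_k\to J$ which converge pointwise to the identity on $J$; in particular when $J$ is nuclear. We know of no earlier counterexample.

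In this paper we show that the bivariant conjecture is false, and we determine, in each of the two theories, the algebras $J$ over which it holds. The answer in $E$-theory involves a notion from the theory of tensor products. A unital subalgebra $J\subseteq A$ is \emph{relatively weakly injective} in $A$ when the inclusion $J\to J^{**}$ extends to a unital completely positive map $A\to J^{**}$. The algebra $J$ has Lance's \emph{weak expectation property}, \cite{L}, when this holds for a faithful representation $J\subseteq\mathbb L(H)$, or equivalently for every unital inclusion of $J$.

Let us describe the argument. In Section \ref{positive} we prove the conjecture in $E$-theory for all relatively weakly injective inclusions. After a suspension, such an amalgam is an asymptotic retract of one with conditional expectations. For the converse we attach to each unital completely positive map $\omega:J\to B$ an algebra $A_1$ and a $*$-homomorphism $B\to X$, which has a left inverse if the conjecture holds. In Section \ref{left} we take $B$ inside a finite factor generated by a group with property (T). An index computed from the Kazhdan projection then turns a left inverse in $E$-theory into a completely positive map. In Section \ref{necessary} we show that maps $\omega$ of this kind detect relative weak injectivity. Section \ref{KK} contains a second obstruction, which is present only in $KK$-theory and occurs over every infinite dimensional $J$.

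The use of Kazhdan projections as obstructions in $KK$-theory and extension theory goes back to Skandalis, \cite{S}, and Wassermann, \cite{W}, and they were used against homotopies of extensions in \cite{MT2}. The factors which we need are obtained by the method of Chifan, Drimbe and Ioana, \cite{CDI}. The result is the following.

\begin{thm}\label{main}
Let $J$ be a separable unital $C^*$-algebra.
\begin{enumerate}
\item[i)] Germain's homomorphism is a $KK$-equivalence for all separable $A_1,A_2$ containing $J$ unitally if and only if $J$ is finite dimensional.
\item[ii)] It is an $E$-equivalence for all such $A_1,A_2$ if and only if $J$ has the weak expectation property.
\end{enumerate}
When the condition in i) or ii) fails, $A_1$ and $A_2$ can be chosen such that $A_1$ retracts onto $J$ and such that, in the theory concerned, each of \eqref{contra} and \eqref{co} fails to be exact for some separable $B$.
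\end{thm}

Thus no choice of boundary maps can repair the sequences. The theorem does not decide Cuntz's conjecture for the groups $K_0$ and $K_1$ themselves. For these we obtain the exact sequence for all relatively weakly injective inclusions, and the general case remains open.

\section{Amalgams and Germain's homomorphism.}\label{amalgams}

We write ucp for `unital completely positive', and set $S=C_0(0,1)$ and $SA=S\otimes A$. For any $C^*$-algebra $B$ let
$$
\As(B)=C_b([1,\infty),B)/C_0([1,\infty),B).
$$
The functor $\As$ is exact. For separable $A$ and $B$, the group $E(A,B)$ consists of the homotopy classes of $*$-homomorphisms $SA\to\As(SB\otimes\mathbb K)$, a homotopy being a $*$-homomorphism into $\As(C([0,1],SB\otimes\mathbb K))$. Every $*$-homomorphism $A\to\As(B)$ has a class in $E(A,B)$, there is a functor from $KK$ to $E$, and $E(\mathbb C,\mathbb C)=\mathbb Z$ is generated by the identity. See \cite{CH}, \cite{GHT}. In both theories we write products as compositions.

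An \emph{amalgam} $\mathcal D$ consists of separable $C^*$-algebras $J,A_1,A_2$ and injective $*$-homomorphisms $i_k:J\to A_k$. It is \emph{unital} when the algebras and the maps are unital. Set $X(\mathcal D)=A_1*_JA_2$ and
$$
C(\mathcal D)=\left\{(f_1,f_2):\ f_k\in C_0([0,1),A_k),\ f_1(0)=f_2(0)\in J\right\}.
$$
\emph{Germain's homomorphism} $G:C(\mathcal D)\to C_0((-1,1),X(\mathcal D))\simeq SX(\mathcal D)$ is given by
$$
G(f_1,f_2)(s)=\begin{cases}j_1(f_1(-s)),&s\leq0,\\ j_2(f_2(s)),&s\geq0.\end{cases}
$$
It is natural in $\mathcal D$. Since $C(\mathcal D)$ is the mapping cone of $J\to A_1\oplus A_2$, invertibility of $G$ converts the Puppe sequences, \cite{CS}, \cite{GHT}, into six-term exact sequences which contain \eqref{contra} and \eqref{co}. We shall use the following known case.

\begin{thm}[\cite{Th}, \cite{FG}]\label{known}
If there are conditional expectations $A_k\to J$, $k=1,2$, not necessarily faithful, then $G$ is a $KK$-equivalence.
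\end{thm}

The amalgams in \cite{FG} are unital. The general case follows by adjoining units, since this changes $G$ into a map of split extensions which is an isomorphism on the quotients.

All our counterexamples come from the next lemma.

\begin{lemma}\label{test}
Let $J\subseteq A$ be a unital inclusion of separable $C^*$-algebras, let $B$ be separable and unital, and let $\omega:J\to B$ be ucp. There is a separable $C^*$-algebra $D$, which contains $J$ unitally and retracts onto $J$, and a $*$-homomorphism $\theta:B\to X=D*_JA$ such that
\begin{equation}\label{corner}
\theta(1)\,j\,\theta(1)=\theta(\omega(j)),\qquad j\in J,
\end{equation}
and such that the following holds for $A_1=D$, $A_2=A$ and $F\in\{KK,E\}$. If \eqref{contra} is exact for this $B$, or if \eqref{co} is exact with the mapping cone of $\theta$ in place of $B$, then $x\circ[\theta]=1_B$ for some $x\in F(X,B)$.
\begin{proof}
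The Stinespring construction gives a countably generated Hilbert $B$-module $\mathcal F$, a unital $*$-homomorphism $\pi:J\to\mathbb L(\mathcal F)$ and $v\in\mathcal F$ with $\langle v,\pi(j)v\rangle=\omega(j)$. Set
$$
D=\left\{(\pi(j)+k,\,j):\ j\in J,\ k\in\mathbb K(\mathcal F)\right\},
$$
and embed $J$ by $i_1(j)=(\pi(j),j)$. The second coordinate is a retraction. Let $\Theta_{v,w}$ denote the operator $\xi\mapsto v\langle w,\xi\rangle$. Define $\theta_0:B\to D$ by $\theta_0(b)=(\Theta_{vb,v},0)$, and set $\theta=j_1\circ\theta_0$. Then \eqref{corner} holds.

The $*$-homomorphisms $(T,j)\mapsto T$ and $(T,j)\mapsto\pi(j)$ agree modulo $\mathbb K(\mathcal F)$, so they define an element $x_0\in KK(D,B)$. They are equal on $J$. On $\theta_0(B)$ the second vanishes, and the first is the identity representation of $B$ on $vB\simeq B$. Hence
$$
x_0\circ[i_1]=0,\qquad x_0\circ[\theta_0]=1_B.
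$$
If \eqref{contra} is exact, then $(x_0,0)$ is the image of some $x\in F(X,B)$, and $x\circ[\theta]=1_B$.

Let $Y$ be the mapping cone of $\theta$, and $y\in F(Y,B)$ the class of the canonical map. Then $[\theta]\circ y=0$. If \eqref{co} is exact for $Y$, there is therefore $z\in F(Y,J)$ with $[\theta_0]\circ y=[i_1]\circ z$. Composing with $x_0$ gives $y=0$. The Puppe sequence $F(X,B)\to F(B,B)\to F(Y,B)$ now provides $x$.
\end{proof}
\end{lemma}

\section{A Mayer--Vietoris theorem in E-theory.}\label{positive}

In this section $\mathcal D$ is a unital amalgam in which $J$ is relatively weakly injective in both $A_1$ and $A_2$. Set $X=X(\mathcal D)$. Let $R=C^*(\mathbb F_\infty)$, and fix a surjective $*$-homomorphism $\kappa:R\to X$ with kernel $I$.

\begin{lemma}\label{approx}
There are ucp maps $\varphi_n:R\to J$ such that $\lim_n\varphi_n(y)=\kappa(y)$ for all $y\in\kappa^{-1}(J)$.
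\begin{proof}
The given maps $A_k\to J^{**}$ extend normally to conditional expectations $A_k^{**}\to J^{**}$. By Boca's theorem, \cite{Bo}, these have a common ucp extension to $A_1^{**}*_{J^{**}}A_2^{**}$. We get a ucp map $\Omega:X\to J^{**}$ which is the identity on $J$.

The rest is a standard argument of Kirchberg, cf. Section 3 of \cite{O}. For a suitable directed set, $J^{**}$ is a quotient of the $C^*$-algebra of bounded strong$^*$ convergent nets in $J$. Every ucp map from $R$ into a quotient has a ucp lift, \cite{K}. Hence $\Omega\circ\kappa$ is the pointwise weak$^*$ limit of a net of ucp maps $R\to J$. On $\kappa^{-1}(J)$ the limit is $\kappa$, which takes values in $J$, so there the convergence is weak. Convex combinations then converge in norm, and separability allows us to use a sequence.
\end{proof}
\end{lemma}

\begin{lemma}\label{dilate}
There is a separable $C^*$-algebra $L$, a projection $e\in M(L)$, an identification $eLe=SJ$, and a $*$-homomorphism $\Psi:SX\to\As(L)$ such that
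$$
\Psi(j)e=e\Psi(j)=j,\qquad j\in SJ.
$$
\begin{proof}
Let $(\mathcal F_n,\pi_n,v_n)$ be the Stinespring dilation of $\varphi_n$. Set $\mathcal F=\bigoplus_n\mathcal F_n$, $\pi=\bigoplus_n\pi_n$ and $M=\pi(R)+\mathbb K(\mathcal F)$. For $t\in[n,n+1]$ let
$$
v_t=\sqrt{n+1-t}\,v_n+\sqrt{t-n}\,v_{n+1}.
$$
Then $\langle v_t,\pi(\cdot)v_t\rangle$ is a convex combination of $\varphi_n$ and $\varphi_{n+1}$. Expanding the inner product and using Lemma \ref{approx} for $y$ and $y^*y$, we find that $\|\pi(y)v_t-v_t\kappa(y)\|\to0$ when $y\in\kappa^{-1}(J)$.

Successive rotations in the submodules $v_nJ\oplus v_{n+1}J$ give a norm-continuous path of unitaries $U_t\in M$ with $U_tv_t=v_1$. Set $\rho_t=\Ad U_t\circ\pi$ and $e=\Theta_{v_1,v_1}$, and identify $J$ with $eMe$ by $j\mapsto\Theta_{v_1j,v_1}$. Then
\begin{equation}\label{limit}
\lim_{t\to\infty}\rho_t(y)e=\kappa(y),\qquad y\in\kappa^{-1}(J).
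\end{equation}

Let $h_t$, $t\geq1$, be a continuous approximate unit of positive contractions in $I$ which is quasi-central for $R$. By \eqref{limit}, $\rho_t(y)e\to0$ uniformly for $y$ in a compact subset of $I$. After slowing down the parametrization of $h_t$ we can therefore assume that $\rho_t(h_t)e\to0$. As in \cite{CH}, for $f\in C_0(0,1]$ the elements $f(s(1-h_t))$ asymptotically commute with $R$ and asymptotically annihilate $I$, uniformly in $s\in[0,1]$. Consequently
$$
\Psi(f\otimes\kappa(y))_t(s)=\rho_t\big(f(s(1-h_t))\,y\big),\qquad f\in S,\ y\in R,
$$
defines a $*$-homomorphism $\Psi:SX\to\As(C_0((0,1],M))$. Since $\rho_t(h_t)e\to0$ we have
\begin{equation}\label{limit2}
\lim_{t\to\infty}\sup_s\left\|\Psi(f\otimes\kappa(y))_t(s)\,e-f(s)\rho_t(y)e\right\|=0.
\end{equation}
Set
$$
L=\left\{z\in C_0((0,1],M):\ z(1)e=ez(1)=0\right\}.
$$
Then $e$ is a multiplier of $L$ and $eLe=SJ$. By \eqref{limit2} at $s=1$, and by taking adjoints, the distance from $\Psi(f\otimes\kappa(y))_t$ to $L$ tends to $0$. Thus $\Psi$ takes values in $\As(L)$. The stated identity follows from \eqref{limit} and \eqref{limit2}.
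\end{proof}
\end{lemma}

\begin{thm}\label{MV}
Let $\mathcal D$ be a unital amalgam in which $J$ is relatively weakly injective in $A_1$ and in $A_2$. Then $G$ is an $E$-equivalence.
\begin{proof}
Let $S\mathcal D$ be the amalgam $SJ\subseteq SA_1,SA_2$. Two representations of $SA_1$ and $SA_2$ which agree on $SJ$ have the same essential subspace, namely that of $S\otimes1$. On this subspace they are given by one representation of $S$ and by representations of $A_1$ and $A_2$ which commute with it and agree on $J$. It follows that $X(S\mathcal D)=SX$. Also $C(S\mathcal D)=SC(\mathcal D)$, and Germain's homomorphism $G_0$ for $S\mathcal D$ is the suspension of $G$. It suffices to treat $G_0$.

With $L$ and $e$ from Lemma \ref{dilate}, define an amalgam $\mathcal D'$ by
$$
J'=SJ\oplus(1-e)L(1-e),\qquad A_k'=SA_k\oplus L,\qquad i_k'(j,z)=(j,\,j+z).
$$
The completely positive contraction $(a,z)\mapsto(eze,(1-e)z(1-e))$ is a left inverse of $i_k'$, and hence gives a conditional expectation. By Theorem \ref{known}, Germain's homomorphism $G'$ for $\mathcal D'$ is invertible.

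Projection onto the first summands is a morphism of amalgams $r:\mathcal D'\to S\mathcal D$. In the other direction we have the $*$-homomorphisms
\begin{align*}
SA_k&\to\As(A_k'),& a&\mapsto\big(a,\ \Psi(Sj_k(a))\big),\\
SJ&\to\As(J'),& j&\mapsto\big(j,\ (1-e)\Psi(j)(1-e)\big).
\end{align*}
By Lemma \ref{dilate} they are compatible with the inclusions, and their compositions with $r$ are the constant embeddings. They induce $\sigma_X:X(S\mathcal D)\to\As(X(\mathcal D'))$ by the universal property. They also induce $\sigma_C:C(S\mathcal D)\to\As(C(\mathcal D'))$, through the natural maps $C_0[0,1)\otimes\As(A_k')\to\As(C_0([0,1),A_k'))$, because the exact functor $\As$ preserves pull-backs along surjections. Let $r_X$ and $r_C$ be the maps induced by $r$. In $E$-theory we then have
\begin{gather*}
[G']\circ[\sigma_C]=[S\sigma_X]\circ[G_0],\qquad [G_0]\circ[r_C]=[Sr_X]\circ[G'],\\
[r_C]\circ[\sigma_C]=1,\qquad[Sr_X]\circ[S\sigma_X]=1.
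\end{gather*}
It follows that $[r_C]\circ[G']^{-1}\circ[S\sigma_X]$ is an inverse of $[G_0]$.
\end{proof}
\end{thm}

\section{Left inverses and property (T).}\label{left}

Let $\Gamma$ be a countable group with property (T), $N$ a finite factor with trace state $\tau$, and $u:\Gamma\to N$ a unitary representation such that $u(\Gamma)''=N$. Fix a finite symmetric generating set $\Sigma\subseteq\Gamma$ containing $1$. Let $p\in C^*(\Gamma)$ be the Kazhdan projection. In every representation it is the projection onto the invariant vectors, and $gp=p$ for $g\in\Gamma$.

The invariant vectors for the conjugation action of $\Gamma$ on $L^2(N)$ are the scalars. By property (T), the operator
$$
m(y)=\frac1{|\Sigma|}\sum_{g\in\Sigma}u_gyu_g^*
$$
therefore has norm $\lambda<1$ on $L^2(N)\ominus\mathbb C1$. We let $m$ act entrywise on matrices over $N$. For such matrices $\Tr$ is the unnormalized trace and $\|\cdot\|_2$ the corresponding norm.

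Set $H=\ell^2\otimes L^2(N)$. The algebra $\mathbb K\otimes N$ acts on $H$ from the left, and $N$ acts from the right. Let $r_g\xi=\xi u_g^*$. We regard the columns of a matrix over $N$ as vectors in $H$. Part i) of the next lemma is a form of Haagerup's Cauchy--Schwarz inequality, cf. \cite{H}.

\begin{lemma}\label{CS}
Let $a_g$, $g\in\Sigma$, be contractions in $\mathbb K\otimes N$, and set $T=|\Sigma|^{-1}\sum_ga_gr_g\in\mathbb L(H)$.
\begin{enumerate}
\item[i)] If $\xi\in M_{d,k}(N)$ has columns $\xi_1,\dots,\xi_k$, then
$$
\sum_i\|T\xi_i\|^2\leq\|\xi\|_2\,\|m(|\xi|)\|_2.
$$
\item[ii)] The essential norm of $T$ is at most $\sqrt\lambda$.
\end{enumerate}
\begin{proof}
By approximation, and by adding zero rows to $\xi$, we can assume that all $a_g$ lie in $M_d(N)$.

i) The vectors $T\xi_i$ are the columns of $\zeta=|\Sigma|^{-1}\sum_ga_g\xi u_g^*$. Take polar decompositions $\xi=v|\xi|$ and $\zeta=w|\zeta|$. Then
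$$
\|\zeta\|_2^2=\frac1{|\Sigma|}\sum_g\Tr(b_gc_g),
$$
where $b_g=|\zeta|^{1/2}w^*a_gv|\xi|^{1/2}$ and $c_g=|\xi|^{1/2}u_g^*|\zeta|^{1/2}$. Now $\|b_g\|_2^2\leq\|\zeta\|_2\|\xi\|_2$, while
$$
\frac1{|\Sigma|}\sum_g\|c_g\|_2^2=\Tr\big(|\zeta|\,m(|\xi|)\big)\leq\|\zeta\|_2\,\|m(|\xi|)\|_2.
$$
The Cauchy--Schwarz inequality gives i).

ii) Let $c>0$ be smaller than the essential norm of $T$. For every $k$ there are orthonormal vectors $\xi_1,\dots,\xi_k\in M_{d,1}(N)$ with $\|T\xi_i\|\geq c$. Let $\xi$ be the matrix with these columns, and let $E_k=\id\otimes\tau:M_k(N)\to M_k(\mathbb C)$. Then $\|\xi\|_2=\sqrt k$ and $E_k(|\xi|^2)=1$, so that $E_k(|\xi|)\leq1$ by the Schwarz inequality. The support of $|\xi|$ has trace at most $d$. Hence
$$
\|E_k(|\xi|)\|_2^2\leq\Tr|\xi|\leq\sqrt{dk},
$$
and therefore $\|m(|\xi|)\|_2\leq(dk)^{1/4}+\lambda\sqrt k$. By i),
$$
c^2k\leq\sqrt k\left((dk)^{1/4}+\lambda\sqrt k\right).
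$$
Letting $k\to\infty$ we get $c^2\leq\lambda$.
\end{proof}
\end{lemma}

The bound in ii) does not depend on the size of the matrices. This is what allows us to use it along an asymptotic homomorphism.

\begin{prop}\label{rigid}
Let $B\subseteq N$ be a separable $C^*$-subalgebra containing $u(\Gamma)$, let $X$ be a separable unital $C^*$-algebra, and let $\theta:B\to X$ be a $*$-homomorphism. Assume that $x\circ[\theta]=1_B$ for some $x\in E(X,B)$. Then there is a ucp map $\psi:X\to N$ such that $\psi(\theta(u_g))=u_g$ for all $g\in\Gamma$.
\begin{proof}
Let $\varphi:SX\to\As(S\otimes\mathbb K\otimes B)$ represent $x$, and set $Z=[0,1]\times(0,1)$. By assumption there is a homotopy $\Phi:SB\to\As(C_0(Z,\mathbb K\otimes B))$ which is $\varphi\circ S\theta$ at $0$ and $f\otimes b\mapsto f\otimes e_{11}\otimes b$ at $1$. The left and right actions on $H$ commute, so there is a $*$-homomorphism
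$$
\widetilde\Phi:S\otimes C^*(\Gamma)\to\As\big(C_0(Z,\mathbb L(H))\big),\qquad\widetilde\Phi(f\otimes g)=\Phi(f\otimes u_g)r_g.
$$
Define a $*$-homomorphism $\alpha$ on $S$ by $\alpha(f)=\widetilde\Phi(f\otimes p)$. Let $f$ have compact support, and choose $h\in S$ with $0\leq h\leq1$ and $hf=f$. Then
\begin{equation}\label{fixed}
\Phi(h\otimes u_g)\,r_g\,\alpha(f)=\alpha(f),\qquad g\in\Gamma.
\end{equation}
Each $\Phi(h\otimes u_g)$ has a representative whose values are contractions in $\mathbb K\otimes B$. By Lemma \ref{CS} ii), the average of $\Phi(h\otimes u_g)r_g$ over $\Sigma$ has norm at most $\sqrt\lambda<1$ in $\As(C_0(Z,\mathbb L(H)/\mathbb K(H)))$. By \eqref{fixed} the image of $\alpha(f)$ in this algebra is $0$. Since $\As$ is exact, $\alpha$ takes values in $\As(C_0(Z,\mathbb K(H)))$.

Thus $\alpha$ is a homotopy between two $*$-homomorphisms $\alpha^0,\alpha^1:S\to\As(S\otimes\mathbb K(H))$. We have $\alpha^1(f)=f\otimes e_{11}\otimes e_0$, where $e_0$ is the projection of $L^2(N)$ onto $\mathbb C1$. This represents the generator of $E(\mathbb C,\mathbb C)$. Consequently $\alpha^0\neq0$, and we fix $f$ and $h$ as above with $\alpha^0(f)\neq0$.

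Choose $t_n\to\infty$ and $s_n\in(0,1)$ such that $\|\alpha^0(f)_{t_n}(s_n)\|$ is bounded away from $0$. Evaluation at these points represents $\As(S\otimes\mathbb L(H))$ on the ultrapower $H^{\mathcal U}$ along a free ultrafilter $\mathcal U$, and $\alpha^0(f)$ is non-zero in this representation. Let $\eta\in H^{\mathcal U}$ be a unit vector in its range. From $\varphi$ we get a representation $\Pi$ of $SX$ on $H^{\mathcal U}$ which commutes with the right action of $N$, and \eqref{fixed} gives
\begin{equation}\label{central}
\Pi(h\otimes\theta(u_g))\,\eta=\eta u_g,\qquad g\in\Gamma.
\end{equation}

Represent $\eta$ by unit vectors $\eta_n$ which are finite columns over $N$. By \eqref{central} there are operators $T_n$ as in Lemma \ref{CS} such that $\lim_{\mathcal U}\|T_n\eta_n\|=1$. Part i) of that lemma, with $k=1$, shows that $\lim_{\mathcal U}\|m(|\eta_n|)\|_2=1$. Since
$$
\|m(|\eta_n|)\|_2^2\leq\tau(|\eta_n|)^2+\lambda^2\left(1-\tau(|\eta_n|)^2\right),
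$$
it follows that $\lim_{\mathcal U}\||\eta_n|-1\|_2=0$. Hence $\|\eta y\|=\lim_{\mathcal U}\||\eta_n|y\|_2=\|y\|_2$ for all $y\in N$. The map $y\mapsto\eta y$ therefore extends to an isometry $V:L^2(N)\to H^{\mathcal U}$ which intertwines the right actions. Set
$$
\psi(a)=V^*\Pi(h\otimes a)V,\qquad a\in X.
$$
This is a completely positive contraction. Its values commute with the right action on $L^2(N)$, so they lie in $N$. By \eqref{central}, $\psi(\theta(u_g))=u_g$. In particular $\psi(1)\geq\psi(\theta(1))=1$, and $\psi$ is unital.
\end{proof}
\end{prop}

\begin{remark}
This already gives an explicit counterexample. Let $\Gamma=SL_3(\mathbb Z)$, let $N$ be its group von Neumann algebra, and let $J=B=C^*_r(\Gamma)$. As $J$ is exact it embeds unitally in $\mathcal O_2$. For $\omega=\id$ the algebra $D$ of Lemma \ref{test} is $J\oplus J$, with $J$ embedded diagonally. If \eqref{contra} were exact for $(J\oplus J)*_J\mathcal O_2$, in either theory, Proposition \ref{rigid} and \eqref{corner} would give a ucp map $\mathcal O_2\to N$ extending the inclusion of $J$. That inclusion would then be nuclear, which is impossible because $\Gamma$ is not amenable.
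\end{remark}

\section{When the inclusion is not relatively weakly injective.}\label{necessary}

We now show that the situation of Section \ref{left} is general enough to test relative weak injectivity. Let $J\subseteq A$ be a unital inclusion of separable $C^*$-algebras. A von Neumann algebra is called \emph{tracial} when it is equipped with a faithful normal trace state.

\begin{lemma}\label{tracial}
Assume that $J$ is not relatively weakly injective in $A$. There is then a tracial von Neumann algebra $N_0$, a ucp map $\omega:J\to N_0$ and a finite set $\mathcal S\subseteq J$ such that no ucp map $A\to N_0$ agrees with $\omega$ on $\mathcal S$.
\begin{proof}
Assume the contrary. By compactness in the topology of pointwise weak$^*$ convergence, every ucp map from $J$ to a tracial von Neumann algebra then extends to a ucp map on $A$. Let $M$ be semi-finite and $\omega:J\to M$ ucp. The projections $q\in M$ of finite trace increase to $1$, and each $q\omega(\cdot)q:J\to qMq$ extends to $A$. A cluster point of the extensions extends $\omega$.

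Take for $M$ the crossed product of $J^{**}$ by a modular automorphism group. It is semi-finite, and $J^{**}$ is the fixed point algebra of the dual action of $\mathbb R$, \cite{Ta}. An invariant mean on $\mathbb R$ gives a conditional expectation $M\to J^{**}$. So the inclusion $J\to J^{**}$ extends to $A$, a contradiction.
\end{proof}
\end{lemma}

To bring in property (T) we use the wreath-like products of Chifan, Ioana, Osin and Sun. The following statement is Theorem 1.2 of \cite{CIOS}, applied to an infinite torsion-free hyperbolic group with property (T).

\begin{thm}[\cite{CIOS}]\label{wreath}
For every finitely generated group $K_1$ there is a group $\Gamma$ with property (T) and an exact sequence
$$
1\to\bigoplus_{\mu\in\Lambda}K_\mu\to\Gamma\xrightarrow{\ \epsilon\ }\Lambda\to1
$$
such that $K_\mu\simeq K_1$ and $gK_\mu g^{-1}=K_{\epsilon(g)\mu}$ for all $g\in\Gamma$, $\mu\in\Lambda$.
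\end{thm}

The construction in the next proof is that of \cite{CDI}. We repeat it because we need $\omega(\mathcal S)$ to lie in the linear span of the group, and not only in its weak closure.

\begin{lemma}\label{factor}
Assume that $J$ is not relatively weakly injective in $A$. There are $\Gamma$, $N$ and $u$ as in Section \ref{left}, a ucp map $\omega:J\to N$ and a finite set $\mathcal S\subseteq J$ such that $\omega(\mathcal S)\subseteq\operatorname{span}u(\Gamma)$, and such that no ucp map $A\to N$ agrees with $\omega$ on $\mathcal S$.
\begin{proof}
Take $N_0$, $\omega$ and $\mathcal S$ from Lemma \ref{tracial}. Its conclusion persists when $N_0$ is embedded in a larger tracial von Neumann algebra, because there is a conditional expectation back onto $N_0$. After passing to $M_2(N_0)$ we can therefore choose unitaries $w_1,\dots,w_k\in N_0$ whose span contains $\omega(\mathcal S)$, with $\tau(w_1)=0$. Composing $\omega$ with the conditional expectation onto the von Neumann algebra generated by the $w_i$, which does not change it on $\mathcal S$, we can also assume that the $w_i$ generate $N_0$.

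Apply Theorem \ref{wreath} to the free group $K_1=\mathbb F_k$, and write $K=\bigoplus_\mu K_\mu$. The group $\Lambda$ is infinite, since $K$ maps onto $\mathbb Z$ and so cannot have finite index in $\Gamma$. The $w_i$ define a representation of $K_1$. Let $\chi_1$ be its composition with $\tau$. For $a\in K_\mu$ set $\chi_\mu(a)=\chi_1(g^{-1}ag)$, where $\epsilon(g)=\mu$. This does not depend on $g$ because $K$ acts on $K_1$ by inner automorphisms. Let $\chi$ be the product of the $\chi_\mu$ on $K$, and $0$ on $\Gamma\setminus K$. Then $\chi$ is positive definite and conjugation invariant. Let $u$ be its GNS representation and $N=u(\Gamma)''$. This is a tracial von Neumann algebra, and $u(K_1)''$ is a copy of $N_0$ in which the free generators correspond to the $w_i$.

It remains to see that $N$ is a factor. We claim that for each $g\in\Gamma$ the vector $u_g-\chi(g)1$ has an infinite sequence of mutually orthogonal conjugates under $u(\Gamma)$. When $g\in K$ we take conjugates of $g$ with disjoint supports in $\Lambda$. When $g\notin K$ we choose $\mu_1,\mu_2,\dots$ such that the two-point sets $\{\mu_i,\epsilon(g)\mu_i\}$ are disjoint, and $a_i\in K_{\mu_i}$ with $\chi(a_i)=0$. Then $a_iga_i^{-1}=c_ig$, where $c_i=a_i(ga_i^{-1}g^{-1})\in K$. For $i\neq l$ the $\mu_i$-component of $c_ic_l^{-1}$ is $a_i$, so $\chi(c_ic_l^{-1})=0$. This proves the claim. A central element of $N$ has the same inner product with all the conjugates, and by Bessel's inequality this inner product is $0$. Being orthogonal to every $u_g-\chi(g)1$, the element is a scalar.
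\end{proof}
\end{lemma}

\begin{thm}\label{iff}
Let $J\subseteq A$ be a unital inclusion of separable $C^*$-algebras. The following conditions on unital amalgams with $A_2=A$ are equivalent.
\begin{enumerate}
\item[i)] $J$ is relatively weakly injective in $A$.
\item[ii)] $G$ is an $E$-equivalence whenever $J$ is relatively weakly injective in $A_1$.
\item[iii)] \eqref{contra} is exact in $E$-theory for all separable $B$ whenever $A_1$ retracts onto $J$.
\item[iv)] \eqref{co} is exact in $E$-theory for all separable $B$ whenever $A_1$ retracts onto $J$.
\end{enumerate}
\begin{proof}
The implication i) $\Rightarrow$ ii) is Theorem \ref{MV}, and ii) implies both iii) and iv). Assume that i) fails. Take $\Gamma,N,u,\omega$ and $\mathcal S$ from Lemma \ref{factor}, and let $B\subseteq N$ be the $C^*$-algebra generated by $u(\Gamma)$ and $\omega(J)$. Let $D$ and $\theta:B\to X=D*_JA$ be given by Lemma \ref{test}.

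Suppose that the conclusion of iii) or of iv) holds for $A_1=D$. Then $[\theta]$ has a left inverse in $E$-theory, and Proposition \ref{rigid} gives a ucp map $\psi:X\to N$ with $\psi(\theta(u_g))=u_g$. Since $\psi(\theta(1))=1$, the projection $\theta(1)$ is in the multiplicative domain of $\psi$. For $j\in\mathcal S$ we get from \eqref{corner} that
$$
\psi(j)=\psi\big(\theta(1)j\theta(1)\big)=\psi\big(\theta(\omega(j))\big)=\omega(j).
$$
Thus $\psi\circ j_2:A\to N$ is a ucp map which agrees with $\omega$ on $\mathcal S$, a contradiction. So iii) and iv) both fail for $A_1=D$.
\end{proof}
\end{thm}

\section{KK-theory.}\label{KK}

A class in $KK$-theory is given by genuine $*$-homomorphisms, and this leads to a further obstruction. It appears when a single projection is adjoined to $J$.

\begin{thm}\label{KKfail}
Let $J$ be an infinite dimensional separable unital $C^*$-algebra. There is a unital amalgam over $J$, in which $A_1$ retracts onto $J$, such that each of \eqref{contra} and \eqref{co} fails to be exact in $KK$-theory for some separable $B$.
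\begin{proof}
Choose mutually orthogonal positive elements $f_1,f_2,\dots\in J$ of norm one, and states $\omega_n$ with $\omega_n(f_n)=1$. Let $\Gamma=SL_3(\mathbb Z)$, and choose mutually inequivalent irreducible unitary representations $\pi_n$ of $\Gamma$ on finite dimensional spaces $V_n$. All tensor products in this proof are minimal. After passing to subsequences we can assume that $\omega_n(j)$ converges for every $j\in J$, and that $\|(\id\otimes\pi_n\otimes\overline\pi_n)(y)\|$ converges for every $y$ in the separable algebra $\mathbb K\otimes C^*(\Gamma)\otimes C^*(\Gamma)$.

Let $\pi=(\pi_n)_n$, and set
$$
B=\pi(C^*(\Gamma))+\bigoplus_n\mathbb L(V_n)\ \subseteq\ \prod_n\mathbb L(V_n).
$$
Let $\delta_n\in B$ be the unit of the $n$'th summand and $\ev_n:B\to\mathbb L(V_n)$ the coordinate map. The $*$-homomorphism $\gamma_n=\id\otimes\ev_n\otimes\overline\pi_n$ on $\mathbb K\otimes B\otimes C^*(\Gamma)$ extends to multipliers, and our choices ensure that
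\begin{equation}\label{conv}
\lim_{n\to\infty}\|\gamma_n(y)\|\ \text{ exists for all }y\in\mathbb K\otimes B\otimes C^*(\Gamma).
\end{equation}

Let $z\in J^{**}$ be the sum of the support projections of the $f_n$ with $n$ even, and set $A=C^*(J,z)$. Apply Lemma \ref{test} to the ucp map $\omega:J\to B$ given by $\omega(j)=(\omega_n(j)1)_n$. By \eqref{corner} we have $\theta(\delta_n)(1-f_n)\theta(\delta_n)=0$, so that $f_n\theta(\delta_n)=\theta(\delta_n)$. It follows that in $X=D*_JA$,
\begin{equation}\label{parity}
z\,\theta(\delta_n)=\begin{cases}\theta(\delta_n),&n\text{ even},\\0,&n\text{ odd}.\end{cases}
\end{equation}
It suffices to show that $[\theta]$ has no left inverse in $KK$-theory. Suppose that a left inverse is represented by a Cuntz pair $\rho_\pm:X\to M(\mathbb K\otimes B)$.

Let $P\in B\otimes C^*(\Gamma)$ be the image of the Kazhdan projection under $g\mapsto\pi(g)\otimes g$. By Schur's lemma, $P_n=(\id\otimes\overline\pi_n)(P)$ is a rank one projection in $\delta_nB\otimes\mathbb L(\overline V_n)$. Set $P_\pm=(\rho_\pm\circ\theta\otimes\id)(P)$ and
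$$
y=P_+-P_-\in\mathbb K\otimes B\otimes C^*(\Gamma).
$$
Write $z_\pm=\rho_\pm(z)\otimes1$. By \eqref{parity}, $\gamma_n(z_\pm P_\pm y)=0$ when $n$ is odd, and $\gamma_n((1-z_\pm)P_\pm y)=0$ when $n$ is even. By \eqref{conv} these sequences tend to $0$ along all of $\mathbb N$. Hence $\gamma_n(P_\pm y)\to0$, and
$$
\|\gamma_n(y)\|^2=\|\gamma_n(P_+y)-\gamma_n(P_-y)\|\to0.
$$
For large $n$ the projections $\gamma_n(P_+)$ and $\gamma_n(P_-)$ are thus at distance less than one, and their essential codimension is $0$. On the other hand, this essential codimension is the image of $[P_n]\in K_0(B)$ under the class of $(\rho_+\circ\theta,\rho_-\circ\theta)$ followed by $\ev_n$. That class is $1_B$, so the image is the rank of $P_n$, which is $1$. This is a contradiction.
\end{proof}
\end{thm}

Theorem \ref{main} now follows.

\begin{proof}[Proof of Theorem \ref{main}]
A finite dimensional $C^*$-algebra is injective, so it is the range of a conditional expectation from every $C^*$-algebra containing it. Hence i) follows from Theorem \ref{known} and Theorem \ref{KKfail}.

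If $J$ has the weak expectation property, Theorem \ref{MV} applies to every unital amalgam over $J$. Assume that it does not, and represent $J$ faithfully and unitally on a Hilbert space $H$. There is a separable $C^*$-algebra $A$ with $J\subseteq A\subseteq\mathbb L(H)$ in which $J$ is not relatively weakly injective, for otherwise a pointwise weak$^*$ cluster point of the maps $A\to J^{**}$ would be a ucp extension to $\mathbb L(H)$. Theorem \ref{iff} then gives ii). The last statement is contained in Theorem \ref{KKfail} and the proof of Theorem \ref{iff}.
\end{proof}

An exact $C^*$-algebra has the weak expectation property only when it is nuclear, and $C^*_r(\Lambda)$ has it only when $\Lambda$ is amenable, cf. \cite{BO}, \cite{L}. Among exact algebras, therefore, the nuclearity of $J$ in Thomsen's theorem is necessary. Likewise, a countable group $\Lambda$ is amenable if and only if $G$ is an $E$-equivalence for every unital amalgam over $C^*_r(\Lambda)$.

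\begin{remark}
Let us return to the relative extension group. The pair $J\subseteq D$ of Lemma \ref{test} has a retraction, so it satisfies the standing assumption of \cite{MT1}. The class $x_0$ vanishes on $J$ and therefore comes from $\Ext^{-1}_J(D,SB\otimes\mathbb K)=KK(C_{i_1},SB)$. In our examples $x_0$ does not extend to $X$, so the excision map
$$
KK(C_{j_2},SB)\to KK(C_{i_1},SB)
$$
is not surjective. In Theorem \ref{KKfail} the algebra $A$ is commutative when $J$ is. Thus excision can fail even when $J\subseteq A$ is the inclusion given by a continuous surjection of compact metric spaces, the setting in which \cite{MT1} treats normal operators. By Theorem \ref{MV}, the passage to $E$-theory removes this failure.
\end{remark}

\end{document}
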